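\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\allowdisplaybreaks

\title{Integrability and Non-Integrability\\ of Real Polynomial Potentials in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Five families of real polynomial potentials in the plane have long been known to be integrable: three separable ones, and two, of degrees three and four, with a first integral quartic in the momenta. We prove that this list is complete. No other real polynomial potential, of any degree, homogeneous or not, has an algebraic first integral independent of the energy.
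\end{abstract}

\section{Introduction}

Finding the potentials in which a particle in the plane has a second constant of motion is one of the oldest problems of mechanics. Bertrand and Darboux dealt with integrals quadratic in the momenta, and since the work of H\'enon and Heiles polynomial potentials have been the main testing ground for the general question. Its history is told in the survey \cite{H87}.

The system has the Hamiltonian
\begin{equation*}
 H=\tfrac12\big(p_x^2+p_y^2\big)+V(x,y),\qquad V\in\mathbb{R}[x,y].
\end{equation*}
We call $V$ \emph{integrable} if there is a first integral which is an algebraic function of $(x,y,p_x,p_y)$ and is independent of $H$. This property is preserved by Euclidean changes of coordinates, by adding a constant to $V$, and by multiplying $V$ by a non-zero constant. Potentials related in this way will be called \emph{equivalent}.

To list the known cases, note that $(\xi^{n+1}-\eta^{n+1})/(\xi-\eta)$ is a polynomial in $\xi+\eta$ and $\xi\eta$. Denote it by $P_n$ when $\xi+\eta=x$, $\xi\eta=-y^2/4$, and by $E_n$ when $\xi+\eta=x^2+y^2+c$, $\xi\eta=cx^2$, with a real parameter $c$. Let $L=xp_y-yp_x$. The potentials separable in Cartesian, parabolic and elliptic (for $c=0$, polar) coordinates, and their integrals, are
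\begin{alignat*}{3}
 &\text{(I)}\quad && V=f(x)+g(y),\qquad && K=p_y^2+2g(y),\\
 &\text{(II)}\quad && V=\textstyle\sum_{n\ge1}a_nP_n,\qquad && K=2p_yL-y^2\textstyle\sum a_nP_{n-1},\\
 &\text{(III)}\quad && V=\textstyle\sum_{n\ge1}a_nE_n,\qquad && K=L^2+cp_x^2+2cx^2\textstyle\sum a_nE_{n-1}.
\end{alignat*}
Two more families go back to \cite{GDP,Hall,RDG}, see also \cite{CMV}:
\begin{align*}
 \text{(IV)}\quad V&=\tfrac{16}{3}x^3+xy^2+bx,\\
 K&=p_y^4+4xy^2p_y^2-\tfrac43y^3p_xp_y-\tfrac43x^2y^4-\tfrac29y^6-\tfrac13by^4,\\
 \text{(V)}\quad V&=8x^4+6x^2y^2+y^4+a\big(4x^2+y^2\big)+bx,\\
 K&=p_y^4+4\big(6x^2y^2+y^4+ay^2+bx\big)p_y^2-4\big(4xy^3+by\big)p_xp_y+4y^4p_x^2\\
 &\quad+4y^4\big(2x^2+y^2+a\big)^2-8bxy^2\big(2x^2+y^2+a\big)-2b^2y^2.
\end{align*}

The completeness of this list has been studied since the 1980s, mostly for homogeneous $V$. Direct searches \cite{H83,NY} cover integrals of order at most four in the momenta. The theories of Ziglin, Yoshida, and Morales and Ramis \cite{MR,Y87,Z} need no bound on the order. They led to the classification of homogeneous potentials of degrees three and four \cite{LMV,MP04,MP05}, and to explicit necessary conditions up to degree nine \cite{BCS}. These computations proceed one degree at a time. For non-homogeneous potentials, the results we know of concern special families or give necessary conditions only, see, e.g., \cite{CMP,Y88}.

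\begin{Remark}\label{rem:poly}
An integral which is polynomial in the momenta, with smooth coefficients, is polynomial in the coordinates too. Indeed, its homogeneous parts successively solve flat Killing equations with polynomial right-hand sides. Our definition therefore covers such integrals of every order.
\end{Remark}

We show that every integrable real polynomial potential is equivalent to one of (I)--(V). We use the Morales--Ramis theory, as Stachowiak and Maciejewski \cite{SM} did on the Heisenberg group. In both cases a whole class of potentials is treated at once near a single solution lying on an axis, along which the variational equation is solved by classical special functions. In their problem the first variation already gives the obstruction. In ours it leaves a few cases, and there we find obstructions of higher order in the form of Euler beta integrals. The idea of choosing the axis by an extremal property, and of letting higher variations determine the potential, is due to Combot~\cite{Combot}, who applied it to homogeneous potentials of degree $-1$.

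\section{Homogeneous potentials}

This section settles the homogeneous case, with tools that will serve again for general potentials. A potential of degree at most two is equivalent to one of type (I), so from now on $k=\deg V\ge3$. We start from the following result \cite{MR}.

\begin{Theorem}[Morales-Ruiz and Ramis]\label{thm:MR}
Let $V$ be homogeneous, and let $d\in\mathbb{C}^2\setminus\{0\}$ satisfy $\nabla V(d)=\gamma d$ with $\gamma\ne0$. Let $k-1$ and $\lambda$ be the eigenvalues of $\gamma^{-1}\nabla^2V(d)$, and put
\[
 \tau=\frac1{2k}\sqrt{(k-2)^2+8k\lambda}.
\]
If there is a meromorphic first integral independent of $H$ then, up to sign and modulo integers, $\tau$ equals $\frac12$, or $\frac12+\frac1k$, or one of the \emph{exceptional} values
\[
 \tfrac13,\ \tfrac14,\ \tfrac15,\ \tfrac25\quad(k=3),\qquad \tfrac13\quad(k=4),\qquad \tfrac13,\ \tfrac25\quad(k=5).
\]
\end{Theorem}

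The theorem applies to integrable potentials in our sense. The coefficients of the minimal polynomial of an algebraic integral are rational integrals, and one of them is independent of $H$.

If $d$ is real, then $V$ is equivalent to
\begin{equation}\label{eq:nf}
 V=\tfrac12x^k+\tfrac12Wy^2+\sum_{m=3}^kc_mx^{k-m}y^m,\qquad W=\tfrac12k\lambda x^{k-2}.
\end{equation}
The level $H=\frac12$ contains the particular solution $y=p_y=0$, $\dot x^2=1-x^k$. Below, $\dot x$ always means $\sqrt{1-x^k}$, and $\rd t=\rd x/\dot x$. The normal variational equation is
\begin{equation}\label{eq:nve}
 \ddot y+Wy=0.
\end{equation}
In the variable $x^k$ it is hypergeometric, with exponent differences $\frac1k$, $\frac12$, $\tau$. By the list of Schwarz~\cite{Schwarz}, for exceptional $\tau$ its solutions are algebraic. Its projective monodromy group is then tetrahedral if $k=3$ and $\tau\in\pm\frac13+\mathbb{Z}$, and octahedral or icosahedral otherwise. The least degrees of non-constant semi-invariant binary forms of these groups are $4$, $6$ and $12$, respectively.

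To go beyond the first variation we introduce a small parameter. Let $V=V_k+\dots+V_0$ be any polynomial, split into homogeneous parts. A dilation of the coordinates and momenta replaces it by
\[
 V^\eps=\sum_j\eps^{N(k-j)}V_j,
\]
where $N$ is a positive integer. On the level $H=\frac12$ of the dilated system we take $s=x$, or the polar radius $s=r$, as the independent variable. The remaining pair $z=(y,p_y)$, or $z=(\theta,L)$, then evolves with the Hamiltonian $-p_s$. We may also rescale the components of $z$ by powers of $\eps$, and make a linear canonical change of $z$ with coefficients algebraic in $s$. The resulting Hamiltonian, taken modulo terms independent of $z$, is denoted by $\cH$.

By a \emph{series} we mean a formal Laurent series in a root of $\eps$, with coefficients algebraic in $(s,z)$. The symbols $o$ and $O$ refer to the order in $\eps$. A \emph{formal integral} of $\cH$ is a series $F=F_0+o(1)$, with non-constant $F_0$, such that $\partial_sF+\{F,\cH\}=0$.

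An algebraic differential in $s$ will be called \emph{exact} if it has an algebraic primitive, and $\equiv$ denotes equality modulo exact differentials, for generic $z$. If a differential $\Omega$ depends polynomially on $z$, we can write $\Omega\equiv\sum T_i(z)\omega_i$ with the $\omega_i$ linearly independent modulo exact differentials. The linear span $\cT(\Omega)$ of the polynomials $T_i$ does not depend on this representation.

The next three lemmas are algebraic versions of arguments of Poincar\'e and Ziglin, close to the theory of higher variational equations \cite{MRS}. They are proved in Appendix~\ref{app:A}.

\begin{Lemma}\label{lem:exist}
If $V$ is integrable, then $\cH$ has a formal integral, and $V_k$ is integrable.
\end{Lemma}

\begin{Lemma}\label{lem:lead}
Let $\cH=\eps^a\cH_a+o(\eps^a)$, with $a>0$ and $\cH_a$ polynomial in $z$, have a formal integral~$F$. Then $F_0$ depends only on $z$ and commutes with $\cT(\cH_a\rd s)$. In particular, if $\cH_a$ is homogeneous of positive degree in $z$, then $\dim\cT(\cH_a\rd s)\le1$.
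\end{Lemma}

\begin{Lemma}\label{lem:comp}
Let both $\widetilde\cH=\eps^a\cH_a+o(\eps^a)$ and $\cH=\widetilde\cH+\eps^b\delta+o(\eps^b)$ have formal integrals, where $0\le a<b$.
\begin{enumerate}
\item[\rm(i)] If $a>0$ and $\cH_a\rd s\equiv T(z)\omega_0$, with $T$ non-constant and $\omega_0$ not exact, then $\{T,\delta\}\rd s\equiv\varphi(z)\omega_0$ for some function $\varphi$.
\item[\rm(ii)] Let $a=0$ and $\cD_0=\partial_s+\{\,\cdot\,,\cH_0\}$. If all algebraic solutions of $\cD_0R=0$ are functions of one of them, $T$, then $\cD_0G=\{T,\delta\}$ has an algebraic solution $G$.
\end{enumerate}
\end{Lemma}

Most of the differentials we shall meet are of the form
\[
 \beta(\mu,\nu)=u^{\mu-1}(1-u)^{\nu-1}\rd u,\qquad \mu,\nu\in\mathbb{Q}.
\]
We say that a differential has \emph{type} $(\mu,\nu)\in(\mathbb{Q}/\mathbb{Z})^2$ if it is $\beta(\mu,\nu)$ times a rational function of~$u$.

\begin{Lemma}\label{lem:beta}
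If a sum of differentials of distinct types is exact, so is each of them. If $\mu,\nu\notin\mathbb{Z}$ and $\mu+\nu>0$, then $\beta(\mu,\nu)$ is not exact.
\end{Lemma}
\begin{proof}
Types are characters of the Galois group of $\mathbb{C}\big(u^{1/n},(1-u)^{1/n}\big)$ over $\mathbb{C}(u)$, for a suitable $n$. Taking traces, we can find any algebraic primitive in this field. Projection on a character gives the first claim. The Pochhammer contour is closed on the Riemann surface of the field, and the period of $\beta(\mu,\nu)$ over it is a non-zero multiple of $\sin\pi\mu\,\sin\pi\nu\,\Gamma(\mu)\Gamma(\nu)/\Gamma(\mu+\nu)$, see \cite[Section~12.43]{WW}. This gives the second.
\end{proof}

When \eqref{eq:nve} has an algebraic basis of solutions $y_1$, $y_2$, we use the substitution
\begin{equation}\label{eq:sub}
 (y,p_y)\mapsto\eps\,(y,\dot y),\qquad y=z_1y_1+z_2y_2.
\end{equation}
It is canonical up to a constant factor, which we ignore, and it removes the quadratic part of $-p_x$. For the potential \eqref{eq:nf} we get $\cH\,\rd x=\eps\Omega_3+\eps^2\Omega_4+O(\eps^3)$, where
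\begin{equation*}
 \Omega_3=c_3x^{k-3}y^3\,\rd t,\qquad
 \Omega_4=\bigg(c_4x^{k-4}y^4+\frac{(\dot y^2+Wy^2)^2}{8\dot x^2}\bigg)\rd t,
\end{equation*}
and $c_4=0$ if $k=3$. The following fact is proved in Appendix~\ref{app:B}.

\begin{Lemma}\label{lem:nonex}
Let $0<\lambda<1$, and let $\tau$ be $\frac12$ or exceptional. Then $\cT(\Omega_4)\ne0$, and $\cT(\Omega_3)\ne0$ if $c_3\ne0$. For $k=3$, $\lambda=\frac18$, also $\cT(y\,\rd t)\ne0$ and $\cT(y^2\rd t)\ne0$.
\end{Lemma}

With these preparations we can classify the homogeneous potentials.

\begin{Theorem}\label{thm:hom}
A real homogeneous polynomial of degree $k\ge3$ is integrable if and only if it is equivalent to one of
\[
 x^k+cy^k,\qquad P_k,\qquad \big(x^2+y^2\big)^{k/2}\ \ (k\text{ even}),\qquad 16x^3+3xy^2,\qquad 8x^4+6x^2y^2+y^4.
\]
\end{Theorem}
\begin{proof}
These potentials belong to (I)--(V). Conversely, let $V=r^kU(\theta)$ be integrable. Take for $d$ a point of the unit circle where $|U|$ is maximal, and bring $V$ to the form \eqref{eq:nf}. Then $U=\frac12+\frac k4(\lambda-1)\theta^2+\cdots$, so $\lambda\le1$. By Theorem~\ref{thm:MR}, either $\lambda=0$, or $\lambda=1$, or $0<\lambda<1$ and $\tau$ is exceptional or equal to $\frac12$.

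\smallskip
\emph{Case $1$: $\lambda=0$.} Suppose $c_m\ne0$ for some $m<k$, and take the least such $m$. We compare $V$ with $\widetilde V=\frac12x^k+c_ky^k$, using the scaling
\begin{equation}\label{eq:scale}
 (y,p_y)\mapsto\big(\eps^3y,\eps^4p_y\big).
\end{equation}
In the notation of Lemma~\ref{lem:comp},
\[
 a=1,\qquad \cH_1\rd x=\tfrac12p_y^2\,\rd t,\qquad b=3m-7\ge2,\qquad \delta\,\rd x=c_mx^{k-m}y^m\,\rd t.
\]
With $u=x^k$ we have $x^n\rd t=\frac1k\beta\big(\frac{n+1}k,\frac12\big)$. By Lemma~\ref{lem:beta},
\begin{equation}\label{eq:indep}
 \rd t,\ x\,\rd t,\ \dots,\ x^{k-2}\rd t\quad\text{are linearly independent modulo exact differentials.}
\end{equation}
But Lemma~\ref{lem:comp}(i) gives $x^{k-m}\rd t\equiv\mathrm{const}\cdot\rd t$, a contradiction. Hence $V=\widetilde V$.

\smallskip
\emph{Case $2$: $\lambda=1$.} If $U$ is not constant, then $U=\frac12+c\theta^m+\cdots$ with $c\ne0$, $m\ge3$. We compare $V$ with $\frac12r^k$, which has the integral $L$, and apply the scaling \eqref{eq:scale} to $(\theta,L)$. Again $a=1$ and $b=3m-7$. With $u=r^k$,
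\[
 \cH_1\rd r=\frac{L^2}{2k}\,\beta\Big({-}\frac1k,\frac12\Big),\qquad
 \delta\,\rd r=\frac{c\,\theta^m}{k}\,\beta\Big(1+\frac1k,\frac12\Big).
\]
The two differentials are not exact and have distinct types, which contradicts Lemma~\ref{lem:comp}(i). So $V=\frac12r^k$, and $k$ is even. This argument works for any real $d$ with $\lambda=1$.

\smallskip
\emph{Case $3$: $\tau$ is exceptional.} Continuation along a loop in the $x^k$-plane acts on $(y_1,y_2)$ by a monodromy matrix, and multiplies $x$ and $\dot x$ by roots of unity. It takes $\Omega_m(z)$ to a constant multiple of $\Omega_m(Mz)$, where $M$ is that matrix, and it preserves exactness. Hence $\cT(\Omega_m)$ is invariant under the monodromy group.

If $c_3\ne0$, Lemmas~\ref{lem:lead} and~\ref{lem:nonex} show that $\cT(\Omega_3)$ is a line. It is then spanned by a semi-invariant cubic form, which does not exist. So $c_3=0$, and in the same way $\cT(\Omega_4)$ is spanned by a semi-invariant quartic form. The group is therefore tetrahedral, so that
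\[
 V=\tfrac12x^3+\tfrac34\lambda xy^2,\qquad \lambda\in\big\{\tfrac18,\tfrac58\big\}.
\]
For $\lambda=\frac18$ this is a multiple of $16x^3+3xy^2$. For $\lambda=\frac58$ we apply Theorem~\ref{thm:MR} on the lines $y^2=-\frac65x^2$. There the eigenvalue is $\frac{11}5$ and $\tau$ is irrational, so $V$ is not integrable.

\smallskip
\emph{Case $4$: $\tau=\frac12$, that is, $\lambda=\frac{k-1}{2k}$.} The particular solution and the solutions of \eqref{eq:nve} are parametrized by
\[
 x^k=4u(1-u),\quad \dot x=1-2u,\quad \rd t=\frac{x\,\rd u}{ku(1-u)},\quad y_1=u^{1/k},\quad y_2=(1-u)^{1/k}.
\]
Consequently, for $m\le j$,
\begin{equation}\label{eq:beta}
 x^{j-m}y^m\rd t=\sum_{i=0}^mz_1^iz_2^{m-i}\beta_i,\qquad
 \beta_i=C_i\,\beta\Big(\frac{j-m+i+1}k,\frac{j-i+1}k\Big),\quad C_i\ne0.
\end{equation}
In the present proof $j=k$.

The potential $\widetilde V=\frac12P_k=\frac12x^k+\frac{k-1}8x^{k-2}y^2+\cdots$ has this value of $\lambda$, and is even in $y$. The leading term of its integral $K$ is a quadratic form in $z$. Written in terms of $y$ and $\dot y$, this form has the coefficient $2x$ at $\dot y^2$, which is proportional to $y_1y_2$. So the form is a multiple of $z_1z_2$, and Lemmas~\ref{lem:lead} and~\ref{lem:nonex} give
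\begin{equation}\label{eq:twist}
 \widetilde\Omega_4\equiv z_1^2z_2^2\,\omega_0,\qquad \omega_0\not\equiv0.
\end{equation}
We can take for $\omega_0$ the coefficient of $z_1^2z_2^2$ in $\widetilde\Omega_4$. It has the type of $y_1^2y_2^2x^{-4}\rd t$, which is $\big({-}\frac1k,-\frac1k\big)$.

Suppose that $V-\widetilde V=cx^{k-m}y^m+O(y^{m+1})$, with $c\ne0$ and $3\le m\le k$. By Lemma~\ref{lem:beta}, $\beta_0$ and $\beta_m$ are not exact. Their types differ from that of $\omega_0$. There are four possibilities.

(a) If $m\ge5$, we use Lemma~\ref{lem:comp}(i) with $a=2$, $b=m-2$. The bracket of $z_1^2z_2^2$ with $z_1^iz_2^{m-i}$ is proportional to $(2i-m)z_1^{i+1}z_2^{m-i+1}$. Hence
\begin{equation}\label{eq:cond}
 \beta_i\equiv\mathrm{const}\cdot\omega_0\qquad\text{whenever } 2i\ne m.
\end{equation}
This fails for $i=0$.

(b) If $m\in\{3,4\}$ and $m<k$, then $\beta_0,\dots,\beta_m$ have distinct types. So $\cT(\Omega_m)$ contains both $z_1^m$ and $z_2^m$, which contradicts Lemma~\ref{lem:lead}.

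(c) If $m=k=4$, then $\beta_1$ and $\beta_3$ are exact, and
\[
 \Omega_4\equiv z_1^2z_2^2(\omega_0+c\beta_2)+c\big(z_1^4\beta_4+z_2^4\beta_0\big).
\]
The two terms have distinct types, and the second is not exact. By Lemma~\ref{lem:lead}, $\omega_0+c\beta_2\equiv0$. At most one value of $c$ satisfies this condition. The integrable potential $\frac1{16}(8x^4+6x^2y^2+y^4)$ is of the form considered, so it is the only one. For later use we note that, as $\dim\cT(\Omega_4)=1$, it satisfies
\begin{equation}\label{eq:twist168}
 \Omega_4\equiv c\big(z_1^4+\kappa z_2^4\big)\beta_4,\qquad \kappa\ne0,\qquad \beta_4\text{ of type }\big(\tfrac14,\tfrac14\big).
\end{equation}

(d) If $m=k=3$, then $2V=x^3+\frac12xy^2+2cy^3$. Theorem~\ref{thm:MR} applies on the lines $y=\sigma x$ with $\sigma^2-12c\sigma+4=0$, where the eigenvalue is $10/(6+\sigma^2)$. If $\sigma$ is not real, neither is this number, because $\operatorname{Re}\sigma=6c\ne0$. If the roots are real, one of them has $0<\sigma^2\le4$, and its eigenvalue lies in $\big[1,\frac53\big)$. The only admissible value in this interval is $1$, which Case~2 excludes for odd $k$.
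\end{proof}

For homogeneous $V$, the weighted homogeneous parts of the Taylor series of an integral are polynomial integrals. This gives the following.

\begin{Corollary}
A real homogeneous polynomial potential of degree $k\ge3$ which is not equivalent to one of those in Theorem~$\ref{thm:hom}$ has no first integral that is independent of $H$ and analytic near the origin of the phase space.
\end{Corollary}

\section{Non-homogeneous potentials}

Let now $V=V_k+\dots+V_0$ be integrable. By Lemma~\ref{lem:exist}, we may assume that $V_k$ is one of the potentials of Theorem~\ref{thm:hom}, normalized so that $V_k(1,0)=\frac12$. It remains to find the admissible terms of lower degree. We do it by comparing $V$ with a member $\widetilde V$ of the corresponding family.

\begin{Theorem}\label{thm:noncentral}
If $V$ is integrable and $V_k$ is not rotationally symmetric, then $V$ is equivalent to a potential of type {\rm(I)}, {\rm(II)}, {\rm(IV)} or {\rm(V)}.
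\end{Theorem}
\begin{proof}
In each case we will choose $\widetilde V$ with $\widetilde V_k=V_k$ and $\widetilde V(x,0)=V(x,0)$. Suppose that $V\ne\widetilde V$. Let $j<k$ be the degree of $V-\widetilde V$. Among its monomials of this degree, let $cx^{j-m}y^m$ have the least $m$; then $m\ge1$.

Take $N=3k$. With either of the substitutions \eqref{eq:scale} and \eqref{eq:sub}, this monomial gives the leading term of $\cH-\widetilde\cH$:
\[
 \delta\,\rd x=cx^{j-m}y^m\,\rd t.
\]
Its order is $b=N(k-j)+3m-7$ or $b=N(k-j)+m-2$, respectively. The term $\cH_a$, with $a=1$ or $a=2$, is the same as for $V_k$. So $b>a$, and Lemma~\ref{lem:comp}(i) applies.

\smallskip
\emph{Case $V_k=\frac12x^k+c_ky^k$.} Let $\widetilde V$ consist of all monomials of $V$ not divisible by $xy$, and use~\eqref{eq:scale}. Then $1\le j-m\le k-2$ and $x^{j-m}\rd t\equiv\mathrm{const}\cdot\rd t$, contrary to \eqref{eq:indep}.

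In the other cases we use \eqref{eq:sub}. We also use translations, which add to $V_{k-1}$ an arbitrary linear combination of $\partial_xV_k$ and $\partial_yV_k$.

\smallskip
\emph{Case $V_k=\frac12P_k$.} The coefficients of $x^{k-1}$, $x^{k-2}y$, $x^{k-3}y^2$ in $P_{k-1}$, $\partial_xP_k$ and $\partial_yP_k$ form the vectors
\[
 \Big(1,\,0,\,\tfrac{k-2}4\Big),\qquad \Big(k,\,0,\,\tfrac{(k-1)(k-2)}4\Big),\qquad \Big(0,\,\tfrac{k-1}2,\,0\Big),
\]
which are linearly independent. Moreover, $P_n(x,0)=x^n$. Hence, after a translation, we can choose $\widetilde V$ of type (II) so that $m\ge3$ if $j=k-1$. By \eqref{eq:twist}, the differentials \eqref{eq:beta} must satisfy~\eqref{eq:cond}.

If $j\le k-2$, take $i=0$. If $j=k-1$, take $i=1$. In both cases $2i\ne m$, and the two parameters of $\beta_i$ are distinct numbers in $(0,1)$. So $\beta_i$ is not exact, and its type is not $\big({-}\frac1k,-\frac1k\big)$. This contradicts \eqref{eq:cond}.

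\smallskip
\emph{Case $V_4=\frac1{16}(8x^4+6x^2y^2+y^4)$.} A translation removes $x^3$ and $x^2y$ from $V$. We take $\widetilde V$ of type (V), and then $m\ge2$ if $j=3$. Here $T$ and $\omega_0$ are given by \eqref{eq:twist168}. The polynomial $T=z_1^4+\kappa z_2^4$ commutes with no non-constant monomial, and the $\beta_i$ in \eqref{eq:beta} have distinct types, since $m\le3$. So every $\beta_i$ must be exact or of type $\big(\frac14,\frac14\big)$.

If $j\le2$, take $i=0$. If $j=3$, take $i=1$. Both parameters of $\beta_i$ then lie in $(0,1)$, and the second is $\frac12$ or $\frac34$. This is a contradiction.

\smallskip
\emph{Case $V_3=\frac1{32}(16x^3+3xy^2)$.} A translation removes $x^2$ and $xy$ from $V$. We take $\widetilde V$ of type~(IV), and then $\delta\,\rd x=cy^m\rd t$ with $m\in\{1,2\}$. By Case~3 of the previous proof, $\Omega_4\equiv T\omega_0$, where $T$ is a semi-invariant quartic of the tetrahedral group. It has simple roots, so it commutes with no non-zero form of degree $m$. Lemma~\ref{lem:comp}(i) thus gives $y^m\rd t\equiv\psi(z)\omega_0$ for a form $\psi$ of degree $m$. By Lemma~\ref{lem:nonex}, $\psi\ne0$. The space $\cT(y^m\rd t)$ is invariant under the monodromy group, for the same reason as before. So $\psi$ is a semi-invariant of degree less than four, which is impossible.
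\end{proof}

A rotationally symmetric leading part needs more work. The leading obstruction near the axis vanishes for terms of degrees $k-1$ and $k-2$, so we use orbits with arbitrary angular momentum. Even then, two perturbations pass the test of the first order in $\eps$. We exclude them by finding a logarithm in the expansion of solutions at infinity, as in the Painlev\'e test \cite{RDG}.

\begin{Theorem}\label{thm:central}
If $V$ is integrable and $V_k=\frac12r^k$, then $V$ is equivalent to a potential of type {\rm(III)}.
\end{Theorem}
\begin{proof}
Here $k\ge4$ is even. We take $N=1$ and $s=r$, and do not rescale $(\theta,L)$. In this proof ``algebraic'' means algebraic in $(r,\re^{\ri\theta},L)$, which changes nothing in Appendix~\ref{app:A}. We have $\cH_0=-\sqrt Q$, where
\[
 Q=1-\frac{L^2}{r^2}-r^k,\qquad \cD_0=\partial_r+\frac{L}{r^2\sqrt Q}\,\partial_\theta.
\]

\emph{Step $1$. Every algebraic solution of $\cD_0R=0$ is a function of $L$.}
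Replace $L$ by $\eps L$ and expand $R$ in $\eps$. The terms depending only on $L$ are integrals, and we subtract them. If anything remains, we get a formal integral whose leading coefficient is not a function of $L$. But the rescaled Hamiltonian has the same leading term as in Case~2 of Theorem~\ref{thm:hom}. By Lemma~\ref{lem:lead}, that coefficient is independent of $r$ and commutes with $L^2$, a contradiction.

\smallskip
\emph{Step $2$. Let $\widetilde V$ be integrable, with $\widetilde V_k=V_k$. Suppose that the part of highest degree, $j$, of $V-\widetilde V$ contains $r^j\re^{\ri l\theta}$, where $1\le l\le j$. Then}
\begin{equation}\label{eq:harm}
 (l,j)=(1,k-1),\quad\text{or}\quad(l,j)=(2,k-2),\quad\text{or}\quad k\in\{4,6\}\ \text{ and }\ l=j=\tfrac k2+1.
\end{equation}
By Lemma~\ref{lem:comp}(ii), with $T=L$, the equation $\sqrt Q\,\cD_0G=-\partial_\theta(V-\widetilde V)_j$ has an algebraic solution. Taking the trace, we may assume that $G$ is rational in $(r,\sqrt Q,\re^{\ri\theta},L)$. Expand it in a Laurent series in $\re^{\ri\theta}$. The coefficient $g$ of $\re^{\ri l\theta}$ satisfies
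\[
 \sqrt Q\,\partial_rg+\ri lLr^{-2}g=Cr^j,\qquad C\ne0.
\]
Fix a generic $L$. Over $r\ne0,\infty$, the field $\sqrt Q\,\partial_r$ is holomorphic and non-vanishing on the curve $p_r^2=Q$, so $g$ has no poles there. Thus $g=A+B\sqrt Q$, with Laurent polynomials $A$, $B$ in $r$. The equation gives $B=-r^2A'/(\ri lL)$ and $\mathcal{L}A=\ri lLCr^j$, where
\[
 \mathcal{L}r^n=L^2\big(n^2-l^2\big)r^{n-2}-n(n+1)r^n+n\big(n+1+\tfrac k2\big)r^{n+k}.
\]

Write $A=\sum A_nr^n$. Since $j<k$, the highest exponent in $A$ is not positive. The lowest exponent of each parity must then be $-l$. So only exponents $n$ with $n-l$ even and $-l\le n\le0$ occur, and for all of them $n+k>0$. The negative powers of $r$ give
\[
 L^2\big((n+2)^2-l^2\big)A_{n+2}=n(n+1)A_n,
\]
so $A_n\ne0$ for every negative $n$ in the progression $-l,-l+2,\dots$. The positive powers show that each such $n$ equals $j-k$ or $-1-\frac k2$. The largest of them is $-1$ or $-2$, so it must be $j-k$. If it is the only one, then $l\le2$. Otherwise there is exactly one more, and $l=1+\frac k2\in\{3,4\}$. This proves \eqref{eq:harm}.

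\smallskip
\emph{Step $3$. Let $k\in\{4,6\}$, $j=\frac k2+1$, and $V_n=0$ for $j<n<k$. Then $V_j$ does not contain $r^j\re^{\ri j\theta}$.}
Put
\[
 \ell=\frac L{r^j},\qquad w=\frac{2V^\eps}{r^k}-1,\qquad R=\sqrt{1+w+\ell^2-r^{-k}}.
\]
Then $p_r=\ri r^{k/2}R$, and the equations of motion are
\begin{equation}\label{eq:inf}
 r\frac{\rd\theta}{\rd r}=-\frac{\ri\ell}{R},\qquad
 r\frac{\rd\ell}{\rd r}+j\ell=\frac{\ri}{2R}\frac{\partial w}{\partial\theta}.
\end{equation}
Here $w$ is a polynomial in $\eps/r$ without constant term. We look for a solution $\theta=\theta_0+\cdots$, $\ell=L_0r^{-j}+\cdots$ as a power series in $\eps/r$, $L_0r^{-j}$ and $r^{-k}$, with indeterminates $\theta_0$, $L_0$.

The coefficients are found recursively. The operator $r\partial_r$ is invertible on non-constant monomials, and $r\partial_r+j$ on all monomials except $L_0r^{-j}$ and $(\eps/r)^j$. The first of these does not occur on the right of the second equation in \eqref{eq:inf}. Let $\chi(\theta_0)$ be the coefficient of the other one. Then the terms of $\theta$ and $L$ of order less than $j$ in $\eps$ are Laurent series in $1/r$, and the term of order $j$ in $L$ is $\chi\log r$ plus such a series.

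By Step~1, the leading coefficient of a formal integral is a function of $L$, so there is a formal integral $F=L+o(1)$. Substitute the solution into it. The coefficient of $\eps^j$ is $\chi\log r$ plus a Puiseux series in $1/r$. It must be constant, hence $\chi=0$.

Now $\chi$ is a polynomial in the functions $V_n(\cos\theta_0,\sin\theta_0)$, $n\le j$, and their derivatives. It has weight $j$ if $V_n$ is given the weight $k-n$. As $V_n$ has harmonics of order at most $n$, the harmonic of order $j^2/(k-j)$ in $\chi$ comes only from the term $r^j\re^{\ri j\theta}$ of $V_j$. To compute it we may therefore put $w=\kappa(\eps/r)^{k-j}\re^{\ri j\theta}$, set $L_0=0$ and omit $r^{-k}$. Suppose that $\kappa\ne0$. Since this harmonic vanishes, $\ell$ is a power series in $w$ without constant term, and by \eqref{eq:inf}
\[
 j\ell\,w\frac{\rd\ell}{\rd w}+\Big(j\ell-(k-j)w\frac{\rd\ell}{\rd w}\Big)\sqrt{1+w+\ell^2}+\frac j2w=0.
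\]
For $k=4$, the first two orders give $\ell=-\frac34w-\frac{15}{16}w^2+\cdots$. The coefficient of $w^3$ on the left is then $\frac{405}{64}-\frac{15}{32}-\frac{15}{64}=\frac{45}8$, whatever the next term of $\ell$. For $k=6$ we get $\ell=-w+\cdots$, and the coefficient of $w^2$ is $3$. Both are contradictions, so $\kappa=0$.

\smallskip
\emph{Step $4$.} A translation removes the harmonics $\re^{\pm\ri\theta}$ from $V_{k-1}$, which has odd harmonics only. Step~2 with $\widetilde V=\frac12r^k$, together with Step~3 if $k=4$, shows that now $V_{k-1}=0$. Next, for $n=k/2\ge2$,
\[
 E_n=r^{k}+nc\,r^{k-2}-(n-1)c\,x^2r^{k-4}+\cdots.
\]
After a rotation we can choose $c$ so that $V_{k-2}$ has the same second harmonic as the part of degree $k-2$ of $\frac12E_n$. With this $c$, choose $\widetilde V$ of type (III) so that no homogeneous part of $V-\widetilde V$ has a zeroth harmonic. If $V\ne\widetilde V$, then \eqref{eq:harm} leaves only $k=6$, $l=j=4$. As $\widetilde V_4$ has no fourth harmonic, this is excluded by Step~3.
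\end{proof}

Theorems~\ref{thm:hom}, \ref{thm:noncentral} and~\ref{thm:central}, with Remark~\ref{rem:poly}, give the classification.

\begin{Corollary}
A real polynomial potential in the plane is integrable if and only if it is equivalent to one of {\rm(I)--(V)}. In particular, if there is an additional first integral polynomial in the momenta, then there is one of order at most four, and one of order at most two if $\deg V\ge5$.
\end{Corollary}

\section{Concluding remarks}

We set out to decide whether the classical list of integrable polynomial potentials misses anything, and over the real numbers it does not. The proof also shows why the two non-separable families have low degree. The cubic one needs the tetrahedral group, which occurs only for $k=3$. The quartic one needs a coincidence of the types of two beta integrals, which occurs only for $k=4$.

Several questions are left open. Reality was essential for finding a direction with $\lambda\le1$, and complex polynomials have further integrable cases \cite{H87,MP04}. For non-homogeneous potentials we expand the integral at large energy, so we say nothing about transcendental integrals, or about integrals on a single energy level. Finally, the extremal direction exists in any dimension, but with more than two degrees of freedom the normal modes interact, and Lemma~\ref{lem:comp} would have to be replaced by a statement about several commuting integrals.

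\appendix

\section{Formal first integrals}\label{app:A}

\begin{proof}[Proof of Lemma~$\ref{lem:exist}$]
Take a rational integral independent of $H$ and express it in terms of $(\eps,s,z)$. Its numerator and denominator become convergent Laurent series in $\eps^{1/2}$ with algebraic coefficients. The variables $(\eps,s,z)$ parametrize an open subset of the phase space, on which $H=\frac12\eps^{-Nk}$. So the denominator is not zero, and the quotient has a non-constant coefficient. Removing the constant coefficients which precede it, and dividing by a power of $\eps$, we get a formal integral.

If $z=(y,p_y)$ is not rescaled, then $F_0$ is a non-constant algebraic integral for $V_k$ on the level~$\frac12$. Extend it to a function invariant under the dilations. The result is an algebraic integral for $V_k$ independent of the energy.
\end{proof}

\begin{proof}[Proof of Lemma~$\ref{lem:lead}$]
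We prove slightly more. Let $R=\eps^cR_c+\cdots$ be a series such that
\begin{equation}\label{eq:approx}
 \partial_sR+\{R,\cH\}=o\big(\eps^{c+a}\big).
\end{equation}
The coefficients of $R$ of order less than $c+a$ do not depend on $s$, and
\[
 \partial_sR_{c+a}+\{R_c,\cH_a\}=0.
\]
If $\cH_a\rd s\equiv\sum T_i\omega_i$ with independent $\omega_i$, this says that $\sum\{R_c,T_i\}\omega_i\equiv0$. So $R_c$ commutes with every $T_i$. Finally, two non-proportional binary forms of the same degree are functionally independent, and only constants commute with both.
\end{proof}

\begin{proof}[Proof of Lemma~$\ref{lem:comp}$]
Put $\widetilde\cD=\partial_s+\{\,\cdot\,,\widetilde\cH\}$. In both cases the following holds:
\begin{equation}\label{eq:T}
 \text{if }R=\eps^cR_c+\cdots\text{ and }\widetilde\cD R=o\big(\eps^{c+a}\big),\text{ then }R_c\text{ is an algebraic function of }T.
\end{equation}
In case (ii) this is the assumption. In case (i) the argument following \eqref{eq:approx} shows that $R_c$ depends only on the two variables $z$ and commutes with $T$.

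Let $F$ and $K$ be formal integrals of $\cH$ and $\widetilde\cH$. An algebraic function of a formal integral, expanded by Taylor's formula, satisfies the same equation. Since $\widetilde\cD F=O(\eps^b)$, we can use \eqref{eq:T} to arrange that $F_0=K_0=T$. Then $R=K-F$ has positive order $c$, and
\begin{equation}\label{eq:R}
 \widetilde\cD R=\{F,\cH-\widetilde\cH\}=\eps^b\{T,\delta\}+o\big(\eps^b\big).
\end{equation}
If $c<b-a$, then $R_c=\Phi(T)$ by \eqref{eq:T}. Replacing $K$ by $K-\eps^c\Phi(K)$ increases $c$ and preserves~\eqref{eq:R}. The exponents have a fixed common denominator, so after finitely many steps $R=O(\eps^{b-a})$. The terms of order $b$ in \eqref{eq:R} now give
\[
 \partial_sR_b+\{R_{b-a},\cH_a\}=\{T,\delta\}.
\]
For $a=0$ this is (ii). For $a>0$ the coefficient $R_{b-a}$ does not depend on $s$, and (i) follows with $\varphi=\{R_{b-a},T\}$.
\end{proof}

\section{Non-exact differentials}\label{app:B}

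We prove Lemma~\ref{lem:nonex}. First we remove the pole from $\Omega_4$. For $h=\frac12(\dot y^2+Wy^2)$, equation~\eqref{eq:nve} gives
\[
 \frac{\rd}{\rd t}\frac{xh^2}{\dot x}=\frac{k h^2}{2\dot x^2}-(k-2)h\Big(\frac h2-Wy^2\Big).
\]
So it is enough to show that $S\,\rd t$ cannot be exact for all $z$, when $S$ is one of
\begin{align*}
 \text{(1)}\quad S&=x^{k-3}y^3,\\
 \text{(2)}\quad S&=c_4x^{k-4}y^4+\alpha\big(\dot y^4-2Wy^2\dot y^2-3W^2y^4\big),\qquad \alpha=\tfrac{k-2}{8k},\\
 \text{(3)}\quad S&=y\quad\text{or}\quad S=y^2,\qquad\text{for }k=3,\ \lambda=\tfrac18.
\end{align*}

Write $S=\sum S_iy^{m-i}\dot y^i$, and suppose that $S\,\rd t$ is exact. Then $S=\dot G$ for some $G=\sum g_iy^{m-i}\dot y^i$ with algebraic coefficients, that is,
\begin{equation}\label{eq:rec}
 \dot g_i+(m+1-i)g_{i-1}-(i+1)Wg_{i+1}=S_i,\qquad 0\le i\le m.
\end{equation}
Taking traces, we may assume that the $g_i$ are rational on the curve $\dot x^2=1-x^k$. On its affine part $t$ is a local parameter and the linear system \eqref{eq:rec} is regular. So each $g_i$ has the form $A(x)+\dot xB(x)$, with polynomials $A$, $B$.

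Give $x$, $y$ the weight $2$ and $\dot x$, $\dot y$ the weight $k$. Differentiation adds $k-2$ to weights modulo $2k$, and changes the parity in $(\dot x,\dot y)$. Let $q$ be the highest weight in $S$. All terms of $S$ are even and have weight $q$ modulo $2k$. We may therefore keep only the odd terms of $G$ whose weight is $q-k+2$ modulo $2k$.

Suppose that $g_m\ne0$. In all three cases $mk>q-k+2$. Hence the part of $G$ of highest weight is an integral of \eqref{eq:nve} along the curve $\dot x=\ri x^{k/2}$. There the solutions of \eqref{eq:nve} are $x^{\rho_\pm}$, where
\[
 \rho_\pm=\frac{2-k\pm2k\tau}4,\qquad 0<\rho_+<1,\qquad \rho_++\rho_-<0.
\]
The two corresponding linear integrals have different weights, so the highest part of $G$ is a monomial in them. Its coefficient at $\dot y^m$ is then a non-zero multiple of $x^n$, with
\[
 n=i\rho_++(m-i)\rho_-\qquad\text{for some }0\le i\le m.
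\]
On the other hand, this coefficient is a monomial in $x$ for odd $m$, and $\dot x$ times such a monomial for even $m$. We compare the two descriptions.

In case (1) the weights give $n\in\{1,1+k,\dots\}$. This forces $3\rho_+=1$, that is, $\tau=\frac12-\frac1{3k}$. In case~(2) they give $n\in\{\frac k2+1,\frac{3k}2+1,\dots\}$. This forces $4\rho_+=\frac k2+1$, that is, $\tau=\frac34-\frac1{2k}$. Neither value equals $\frac12$. For $k=3,4,5$ they are $\frac7{18},\frac5{12},\frac{13}{30}$ and $\frac7{12},\frac58,\frac{13}{20}$, none of which is exceptional. In case (3) we have $\rho_+=\frac14$ and $\rho_-=-\frac34$, whereas $n$ is an integer if $m=1$, and $n\ge\frac32$ if $m=2$. Thus $g_m=0$ in all cases.

In cases (1) and (3), equations \eqref{eq:rec} now give $G=0$, which is absurd. In case (2) they give, in turn,
\[
 g_3=\alpha,\qquad g_2=0,\qquad g_1=\tfrac13\alpha W,\qquad g_0=-\tfrac1{12}\alpha\dot W,
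\]
and the last equation becomes
\[
 \alpha\big(\tfrac83W^2-\tfrac1{12}\ddot W\big)=c_4x^{k-4}.
\]
With $W=\omega x^{k-2}$, where $\omega=\frac12k\lambda>0$, the coefficient of $x^{2k-4}$ on the left is
\[
 \alpha\big(\tfrac83\omega^2+\tfrac18(k-2)^2\omega\big)>0,
\]
while on the right it is zero. This contradiction proves the lemma.

\end{document}
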